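\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}\newcommand{\Pb}{\mathbf P}\newcommand{\dd}{\mathrm d}
\newcommand{\eps}{\varepsilon}\newcommand{\fK}{\mathfrak K}\newcommand{\be}{\mathbf e}
\newcommand{\cJ}{\mathcal J}\newcommand{\cX}{\mathcal X}\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}\newcommand{\cD}{\mathcal D}\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}\newcommand{\cT}{\mathcal T}\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cc}{\mathrm{c.c.}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}\newtheorem{remark}[theorem]{Remark}
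\numberwithin{equation}{section}
\begin{document}
\title{Chaos in 2d Navier--Stokes driven by homogeneous white noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the untruncated 2d Navier--Stokes equations on the square torus can be chaotic when their only forcing is a mean-zero, translation-invariant, white-in-time Gaussian noise. At any viscosity, and starting from any sufficiently smooth power-law spectrum, the top Lyapunov exponent can be given any prescribed real value by increasing finitely many Fourier amplitudes. The proof shows that a) weak shear noise spread over many small scales acts as an anisotropic eddy viscosity, globally in phase space, and the Lyapunov exponent passes to this limit; and b) when the effective viscosity nearly vanishes on the two Fourier axes, a cellular flow forms spontaneously and its position moves like a tracer in an incompressible Brownian flow.
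\end{abstract}
\setcounter{tocdepth}{1}{\small\tableofcontents}

\section{Introduction}

A randomly stirred fluid is expected to amplify small errors at an exponential rate, but this has been proved in very few models. We consider the Navier--Stokes equations on $\T^2=\R^2/2\pi\Z^2$ with forcing that is white in time and statistically homogeneous in space:
\begin{equation}\label{NS}
\dd u+(u\cdot\nabla u+\nabla p-\nu\Delta u)\,\dd t=\sum_{k\ne0}\sigma_ke_k\,\dd W_k,\qquad \operatorname{div}u=0 .
\end{equation}
For the spectra $\sigma$ considered below there is a unique stationary measure \cite{KS}. If $\Phi^t$ is the stochastic flow, the subadditive ergodic theorem gives a deterministic exponent
\[
\lambda_1=\lim_{t\to\infty}\frac1t\log\|D_u\Phi^t\| ,
\]
and \eqref{NS} is called \emph{chaotic} when $\lambda_1>0$.

Bedrossian and Punshon-Smith \cite{BP} proved that large Galerkin truncations of \eqref{NS} are chaotic at small viscosity, using the criterion of \cite{BBPS}. That criterion rests on an identity containing the dimension and the sum of all exponents, neither of which is finite for the PDE. For the PDE, even the bound $\lambda_1>-\infty$ is recent \cite{HR,HPRY}, as is uniqueness of the stationary measure of the projective process \cite{LLL,PR}.

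The positive results known to us need an extra ingredient. Lian, Liu, Lu and Zhang \cite{LLLZ} construct steady forces for which weak noise gives $\lambda_1>0$. Cadiot \cite{Ca} finds a horseshoe in a deterministic Kolmogorov flow. Hairer and Stacy \cite{HS} obtain positive exponents for Galerkin systems on an invariant subspace. In \eqref{NS} there is no deterministic force, and by symmetry the mean Reynolds stress exerts none. Any structure that carries the chaos must therefore be created by the flow.

In this paper we produce such a structure. The idea is to use small-scale noise to change the viscosity felt by the large scales, until the large scales can be analyzed by hand. Two difficulties arise. The stationary measure must be controlled although the total forcing is very large. In addition, a Lyapunov exponent must be bounded from below through a singular limit in infinite dimensions.

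\subsection{2d stochastic Navier--Stokes equations}
Put $e_k=i|k|^{-1}k^\perp e^{ik\cdot x}$ for $k\in\Z^2\setminus\{0\}$. The $W_k$ are complex Brownian motions with standard real and imaginary parts, independent except for $W_{-k}=\overline{W_k}$. Fix $\alpha\ge100$. A spectrum is \emph{admissible} if $\sigma_{-k}=\sigma_k$ and
\[
0<\inf_k|k|^\alpha\sigma_k\le\sup_k|k|^\alpha\sigma_k<\infty .
\]
We call $\sigma'$ a \emph{finite increase} of $\sigma$ if $\sigma'\ge\sigma$ and the two differ at finitely many $k$. We write $|\cdot|_s$ for the $H^s$ norm and $\cP$ for the Leray projection. The Euler nonlinearity acts on vorticity modes by $\dot\omega_k=\frac12\sum_{l+m=k}c(l,m)\omega_l\omega_m$, where
\begin{equation}\label{coef}
c(l,m)=(l\times m)\left(|m|^{-2}-|l|^{-2}\right).
\end{equation}

\subsection{Main results}
\begin{theorem}\label{main}
Let $\nu>0$, let $\sigma^0$ be admissible, and let $\lambda\in\R$. Then \eqref{NS} has $\lambda_1=\lambda$ for some finite increase $\sigma$ of $\sigma^0$. Moreover, $\lambda_1$ is continuous on admissible spectra for the norm $\sup_k|k|^\alpha|\sigma_k|$. In particular, the chaotic spectra form a nonempty open set, on which $\lambda_1/\nu$ is unbounded.
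\end{theorem}

Section \ref{s:pre} sets up the projective process and reduces Theorem \ref{main} to two statements. One is chaos for a strongly anisotropic viscosity (Proposition \ref{aniso}), proved in Section \ref{s:aniso}. The other is an eddy viscosity limit for Lyapunov exponents (Proposition \ref{step}). Section \ref{s:global} proves the global estimate behind that limit, and Section \ref{s:limit} identifies it. Appendix \ref{s:key} contains a lemma on tangent vectors that is used throughout.

\subsection{Remarks}
\begin{remark}
The spectrum in Theorem \ref{main} depends on $\nu$. We do not prove the conjecture that a \emph{fixed} spectrum is chaotic for all small $\nu$. Applying the theorem repeatedly does show that $\lambda_1$ can change sign infinitely often along an increasing sequence of spectra.
\end{remark}
\begin{remark}
Unlike \cite{BP}, we force every mode, as in \cite{HPRY,PR}, and we treat only the square torus. Nondegeneracy of the noise is needed for Lemma \ref{key}. The bound on $\alpha$ is not optimized.
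\end{remark}
\begin{remark}
Negative eddy viscosity of shear flows is classical at the level of linear theory and formal expansions \cite{MS,Si,YS,DF}. For rigorous two-scale limits with additive noise, in a different scaling, see \cite{DP}. The idea that noise destabilizes high-frequency tangent vectors is from \cite{HR,HPRY}, and the operators $H^q$ of Appendix \ref{s:key} are those of \cite{BP}. Section \ref{s:aniso} ends with a Brownian flow of the kind studied in \cite{LJ}, namely the four-mode model of \cite{CC}.
\end{remark}

\section{Preliminaries: the projective process and chaos}\label{s:pre}

\subsection{General viscosities}
By rescaling time, velocity and noise we take $\nu=1$. We will pass through the systems
\begin{equation}\label{sys}
\dd u=(-\Gamma u+B(u,u))\,\dd t+\sum_k\sigma_ke_k\,\dd W_k,\qquad \dot\xi=-\Gamma\xi+2B(u,\xi).
\end{equation}
Here $B(u,v)=-\frac12\cP\operatorname{div}(u\otimes v+v\otimes u)$, and $\Gamma$ is a Fourier multiplier with even symbol $\gamma$. Let $\cJ_{t,t'}$ send $\xi_t$ to $\xi_{t'}$. Its norm is always taken on $H^{-2}$.

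We also allow \emph{twisted} systems, in which $B$ is conjugated by the unitary multiplier $e^{iM_tm(D)}$. Here $m$ is real and odd, $|m(k)|\le|k|$, and $M$ is a deterministic path. A system has \emph{size} at most $\fK\ge2$ if $\gamma/|k|^2$ and $|k|^\alpha\sigma_k$ lie in $[1/\fK,\fK]$, and $|M_t-M_{t'}|\le\fK|t-t'|^{1/3}$ for $|t-t'|\le1$.

The usual moment estimates \cite[Chapter 2]{KS} use only conservation of energy and enstrophy and the moduli of the coefficients \eqref{coef}. They therefore apply here, and for $1\le s\le90$ give
\begin{equation}\label{mom}
\E\sup_{[t,t+1]}|u|_s^q\le C_q\fK^{C_q}\big(1+e^{-t/\fK}|u_0|_s^{C_q}\big).
\end{equation}
Likewise, short-time parabolic smoothing holds with constants polynomial in $\fK$, in norms of $u$, and in the inverse of the elapsed time.

Define $\Lambda(\xi)=\br{\Gamma\xi,\xi}_{-2}/|\xi|_{-2}^2$. Since $|B(u,\xi)|_{-2}\lesssim|u|_4|\xi|_{-1}$, the log-convexity computation of \cite{BT} gives
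\begin{equation}\label{conv}
\dot\Lambda\le C\fK|u|_4^2\Lambda,\qquad
\Big|\frac{\dd}{\dd t}\log|\xi|_{-2}+\Lambda\Big|\le\frac\Lambda2+C\fK|u|_4^2 .
\end{equation}
Only the lower bound on $\gamma$ enters \eqref{conv}.

\subsection{Tangent vectors}
The next lemma says that a vector of moderate frequency cannot do much worse than the best vector. It is proved in Appendix \ref{s:key}.

\begin{lemma}\label{key}
There is $C_0=C_0(\alpha)$ with the following property. Consider a system of size at most $\Theta$, a time $T\in[1/\Theta,\Theta]$, and deterministic data with $\Lambda(\xi_0)\le\Theta$. Let $G$ be the event
\[
\sup_{[0,T]}|u|_{30}\le\Theta,\qquad\sup_{0\le t\le t'\le T}\|\cJ_{t,t'}\|\le\Theta,\qquad\|\cJ_{0,T}\|\ge1/\Theta .
\]
Then $\Pb\big(|\xi_T|_{-2}\le\Theta^{-C_0}|\xi_0|_{-2}\big)\le\Pb(G^c)+1/\Theta$.
\end{lemma}

\begin{lemma}\label{chain}
Let $x\ge\fK^{10}$ and $\rho=\Pb(\sup_{[0,2]}|u|_{30}>x^{1/10})$. For every $q$, outside an event of probability $C_qx^{-q}+x^5\rho$, the bound $\Lambda(\xi_0)\le x^2$ implies
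\[
\sup_{[1/2,1]}\Lambda(\xi_t)\le x^{7/4},\qquad\sup_{[0,1]}\big|\log(|\xi_t|_{-2}/|\xi_0|_{-2})\big|\le x^4 .
\]
\end{lemma}
\begin{proof}
We may assume $x$ is large. Let $c_0=100C_0$, $t_0=0$, and
\[
L_n=\max(x,\Lambda(\xi_{t_n})),\qquad t_{n+1}=t_n+c_0\log x/L_n .
\]
Stop if $L_n>x^3$, if $|u|_{30}$ exceeds $x^{1/10}$ during the step, or if the conditional probability of the latter exceeds $1/x$. At most $x^3$ steps are needed to reach time $1$. Hence the last two rules cost at most $x^5\rho$.

Within a step, \eqref{conv} shows that $\Lambda$ never exceeds twice an earlier value and that $|\xi|_{-2}$ changes by a factor in $[x^{-4c_0},2]$. It also shows that $\|\cJ\|\le2$ and that a lowest Fourier mode keeps half its norm. By Lemma \ref{key} with $\Theta=x^4$, with conditional probability at least $1-2/x$ the step decreases $\log|\xi|_{-2}$ by at most $4C_0\log x$. By \eqref{conv} this decrease is at least $\frac14(t_{n+1}-t_n)\Lambda(\xi_{t_{n+1}})-1$.

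Thus $L_{n+1}\le\max(x,L_n/3)$ with that probability, and $L_{n+1}\le3L_n$ otherwise. For the killed chain it follows that $\E L_{n+1}^q\le\frac12\E L_n^q+x^q$, so $\E L_n^q\le2^{-n}x^{2q}+2x^q$. Outside probability $Cx^{3-q/2}$, therefore, all $L_n$ are at most $x^3$, and $L_n\le x^{3/2}$ for $n\ge q\log_2x$. These initial steps take time $o(1)$. Since $q$ is arbitrary, both claims follow.
\end{proof}

\begin{remark}\label{robust}
The proof leaves room for errors. It still applies if, on each step, $\xi$ is only within $x^{-5c_0}|\xi_{t_n}|_{-2}$ in $H^{-1}$ of an exact solution of a system of size at most $x^{1/10}$.
\end{remark}

A \emph{stationary projective solution} is a solution of \eqref{sys} for which $(u_t,\xi_t/|\xi_t|_{-2})$ is stationary. Let $\cX(\gamma,\sigma)$ be the set of values taken on such solutions by
\[
\chi=\E\log\big(|\xi_1|_{-2}/|\xi_0|_{-2}\big).
\]

\begin{proposition}\label{crude}
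For an untwisted system of size at most $\fK$, the set $\cX$ is nonempty, and every stationary projective solution satisfies
\[
\E\Lambda(\xi_0)^q+\E\big|\log(|\xi_1|_{-2}/|\xi_0|_{-2})\big|^q\le C_q\fK^{C_q}.
\]
If $\gamma=|k|^2$, then $\cX=\{\lambda_1\}$ and $\lambda_1$ is continuous in $\sigma$.
\end{proposition}
\begin{proof}
For stationary $u$, Lemma \ref{chain} and \eqref{mom} give
\[
\Pb(\Lambda(\xi_{t+1})>x^{7/4})\le\Pb(\Lambda(\xi_t)>x^2)+C_q\fK^{C_q}x^{-q}.
\]
Iterating $x\mapsto x^{8/7}$ proves the bound on $\Lambda$, and Lemma \ref{chain} then gives the other bound. The same iteration gives tightness from a fixed smooth $\xi_0$, so the Krylov--Bogolyubov argument shows $\cX\ne\emptyset$.

For $\gamma=|k|^2$ and admissible $\sigma$, \cite[Corollary 1.3]{PR} states that $t^{-1}\log|\xi_t|_1\to\lambda_1$ almost surely for all deterministic data with $\xi_0\ne0$. The ratio $|\xi_t|_1/|\xi_t|_{-2}$ is stationary, so $\chi=\lambda_1$. If $\sigma^n\to\sigma$, the bounds above give tightness and uniform integrability. Any limit is a stationary projective solution for $\sigma$, which proves continuity.
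\end{proof}

\subsection{Application to the Navier--Stokes equations}
For a positive definite quartic form $Q$, write $\cX(Q,\sigma)=\cX(Q/|k|^2,\sigma)$. The Laplacian corresponds to $Q=|k|^4$.

\begin{proposition}\label{step}
Let $n$ be a unit vector along an axis or a diagonal. Let $k_\parallel,k_\perp$ be the coordinates along and across $n$, and suppose $Q$ is even in $k_\parallel$. There is $s_0>0$, locally uniform in $Q$, with the following property. For $0<s\le s_0$ and admissible $\sigma$ there are finite increases $\sigma^K$, $K\to\infty$, such that every sequence $\chi_K\in\cX(Q,\sigma^K)$ is bounded and has its limit points in $\cX(Q^s,\sigma)$, where
\[
Q^s=Q+s\,k_\perp^2(5k_\parallel^2-k_\perp^2).
\]
\end{proposition}

\begin{proposition}\label{aniso}
Let $\sigma^0$ be admissible. There is $M_0\ge1$ such that for all large $R$, with $\eps=R^{-M_0}$, some finite increase $\sigma$ of $\eps^{3/2}\sigma^0$ satisfies
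\[
\cX(|k|^4+\eps^{-2}k_1^2k_2^2,\sigma)\subset[\tfrac12R^{-1/4},\infty).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Call $Q$ \emph{reachable} if it is obtained from $|k|^4$ by finitely many of the steps $Q\mapsto Q^s$. Suppose $Q$ is reachable and $\cX(Q,\sigma)$ lies in an open interval $I$. Undoing the steps one at a time, with $K$ large each time, we find a finite increase of $\sigma$ for which \eqref{NS} has $\lambda_1\in I$.

A step along each diagonal adds $s(3(k_1^2-k_2^2)^2-|k|^4)$ in total. A step along each axis adds $s(12k_1^2k_2^2-|k|^4)$ in total. Performed in this order, the four steps satisfy the evenness condition and add $s|k|^4$. Thus every $\mu|k|^4$ with $\mu\ge1$ is reachable. Further axis steps then reach $\mu(|k|^4+\eps^{-2}k_1^2k_2^2)$ for every $\mu\ge1$ and $\eps>0$.

By scaling, $\cX(\mu Q,\mu^{3/2}\sigma)=\mu\cX(Q,\sigma)$. Taking $\mu=1/\eps$ in Proposition \ref{aniso} gives finite increases of $\sigma^0$ with $\lambda_1\ge R^{M_0-1/4}/3$. On the other hand, $\E|u|_4^2\to0$ for the system $(|k|^4,\mu^{-3/2}\sigma^0)$ as $\mu\to\infty$. So \eqref{conv} gives $\cX(\mu|k|^4,\sigma^0)\subset(-\infty,-\mu/3)$ for large $\mu$, and hence finite increases with $\lambda_1<-\mu/3$. Finite increases of $\sigma^0$ form a convex set, so continuity of $\lambda_1$ finishes the proof.
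\end{proof}

\section{Chaos for a strongly anisotropic viscosity}\label{s:aniso}

Here we prove Proposition \ref{aniso}. Let $g=k_1^2k_2^2/|k|^2$ and $w=\eps\operatorname{curl}u$. Then
\[
\dd w=\big(\eps^{-1}N(w,w)-(|k|^2+\eps^{-2}g)w\big)\dd t+\text{noise},
\]
where $N$ has coefficients \eqref{coef}. Put $\kappa=R^{-1/4}$. To the given noise on $w$, which has size $O(\eps^{5/2})$, add independent noise of amplitude
\[
R^{-1}\text{ on }|k|=1,\qquad4\sqrt R\text{ on }|k|=2,\qquad\eps^{-1}\sqrt\kappa\text{ on }(\pm1,\pm1).
\]
Let $\zeta$ be the stationary solution of the linear equation driven by the last of these.

In this section $\xi$ is the variation of $w$, and $T=\lceil R^{1/20}\rceil$. Exponents in $R^C$ do not depend on $M_0$, which is chosen last. An event holds \emph{with overwhelming probability} (w.o.p.) if it fails with probability $O(R^{-q})$ for every $q$. We write $Y\prec Y'$ if $Y\le R^\delta Y'$ w.o.p.\ for every $\delta>0$. For example $|\zeta|_0^2\prec\kappa$ on $[-5T,1]$. Fix a stationary projective solution.

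\subsection{Reduction to the axes}
Call modes on the axes \emph{slow} and all others \emph{fast}, with subscripts $\mathrm s$ and $\mathrm f$. Fast modes have $g\ge\frac12\min(k_1^2,k_2^2)\ge\frac12$. By \eqref{coef}, three slow modes never interact and $N(\zeta,\zeta)=0$. Also, $\zeta$ couples slow modes to slow modes only within the shell $|k|=1$, where it acts antisymmetrically.

\begin{lemma}\label{apriori}
On $[-4T,1]$ we have $|w|_0^2\prec R$. W.o.p., $|w|_{60}\le R^C$, $|w_{\rm f}-\zeta|_{59}\le\eps R^C$, and every tangent solution satisfies
\begin{equation}\label{tanH}
\tfrac{\dd}{\dd t}|\xi|_{30}^2+4|\xi|_{30}^2+\tfrac14\eps^{-2}|\xi_{\rm f}|_{30}^2\le R^C|\xi_{\rm s}|_0^2 .
\end{equation}
\end{lemma}
\begin{proof}
Let $w'=w-\zeta$. The symmetric part of $N(\zeta,\cdot)$ on $H^s$ is bounded by $C|\zeta|_0$ and has no slow--slow block. Its contribution to the $H^s$ estimate is thus at most $C\eps^{-1}|\zeta|_0|w'|_s|w'_{\rm f}|_s$, which the dissipation absorbs. For $s=0$ there is no other cubic term, and the noise injects enstrophy at rate $O(R)$. Starting from \eqref{mom} at time $-5T$, we get $|w|_0^2\prec R$.

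For $s=60$, let $F$ have Fourier coefficients $|k|^s|w'_k|$. After symmetrization, the coefficient of a triad in $\br{N(w',w'),w'}_s$ is bounded by $C$ times the product of its two largest weights $|k|^s$. One of those two modes is fast. Hence
\[
\eps^{-1}|\br{N(w',w'),w'}_s|\lesssim\eps^{-1}|w'|_0\big(\|F_{\rm s}\|_{L^\infty}|F_{\rm f}|_0+\|F_{\rm f}\|_{L^4}^2\big).
\]
As $F_{\rm s}$ is a sum of two functions of one variable, $\|F_{\rm s}\|_{L^\infty}^2\lesssim|F|_0|F|_1$. The anisotropic Ladyzhenskaya inequality, applied separately on $|k_1|\ge|k_2|$ and $|k_1|<|k_2|$, gives $\|F_{\rm f}\|_{L^4}^2\lesssim|g^{1/2}F|_0^{3/2}|F|_1^{1/2}$. Since $\eps^{1/2}|w'|_0\ll1$, Young's inequality and interpolation absorb both terms up to $R^C$. This bounds $|w|_{60}$. Duhamel's formula for the fast modes then bounds $w'_{\rm f}$.

Finally, the symmetric part of $\eps^{-1}N(w,\cdot)$ contributes at most $R^C(|\xi|_{30}^2+\eps^{-1}|\xi|_{30}|\xi_{\rm f}|_{30})$, because its slow--slow block involves only $w'_{\rm f}$. Young's inequality and interpolation give \eqref{tanH}.
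\end{proof}

\begin{lemma}\label{axes}
There are polynomial functions $a_n=w_{(n,0)}+O(\eps)$ and $b_n=w_{(0,n)}+O(\eps)$ of $w$, for $n\ge1$, such that, up to errors,
\begin{equation}\label{red}
\begin{aligned}
\dd a_n&=\Big(-n^2+\kappa D_n-2\sum_{m\ge1}\frac{n^2-m^2}{m^4}|b_m|^2\Big)a_n\dd t+\varsigma_n\dd W^a_n
+1_{n=1}\sqrt\kappa\,(-\bar b_1\dd W_++b_1\dd W_-),\\
\dd b_n&=\Big(-n^2+\kappa D_n-2\sum_{m\ge1}\frac{n^2-m^2}{m^4}|a_m|^2\Big)b_n\dd t+\varsigma_n\dd W^b_n
+1_{n=1}\sqrt\kappa\,(\bar a_1\dd W_+-a_1\dd\overline{W_-}).
\end{aligned}
\end{equation}
Here $W_\pm$ drives the mode $(1,\pm1)$, the $D_n=O(n^2)$ are real, $\varsigma_1=R^{-1}$, $\varsigma_2=4\sqrt R$, and $\varsigma_n=0$ for $n\ge3$. Under the bounds of Lemma \ref{apriori}, the errors in the drift and diffusion coefficients are $O(\eps R^C)$ in $H^{10}$. The variations $\delta a_n,\delta b_n$ solve the linearization of \eqref{red}, with errors $O(R^C(\eps|\xi|_{30}+|\xi_{\rm f}|_{30}))$.
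\end{lemma}
\begin{proof}
We use perturbed test functions \cite{PSV}. Write the generator as $\eps^{-2}\cL_0+\eps^{-1}\cL_1+\cL_2$. Here $\cL_0$ consists of the damping $g$ and the added noise on $(\pm1,\pm1)$, and $\cL_1$ is the vector field $N(w,w)$. For slow $k$ put
\[
f_1=\sum_{l+m=k}\frac{c(l,m)w_lw_m}{2(g_l+g_m)},\qquad\text{so that}\quad\cL_0f_1=-\cL_1w_k .
\]
Terms with $l,m$ both slow vanish and are omitted.

The average of the cubic polynomial $\cL_1f_1$ under the invariant law of $\cL_0$ has two parts. Monomials $w_qw_{-q}w_k$ with $q=(\pm1,\pm1)$ give $\kappa D_nw_k$. For $k=(n,0)$ and $q=(n,m)$, the purely slow monomials give
\[
g_q^{-1}c(q,(0,-m))\,c(k,(0,m))\,|w_{(0,m)}|^2w_k=-\frac{n^2-m^2}{m^4}|w_{(0,m)}|^2w_k ,
\]
to be summed over $m\ne0$. Let $f_2$ be the cubic polynomial for which $-\cL_0f_2$ is $\cL_1f_1$ minus its average. All denominators in $f_1$ and $f_2$ are at least $1/2$, so these maps lose at most four derivatives.

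Then $w_k+\eps f_1+\eps^2f_2$ has the stated drift, up to $\eps$ times a polynomial map of $w$. The noise on $q=(\pm1,\pm1)$ contributes
\[
\sqrt\kappa\,c(q,k-q)(g_q+g_{k-q})^{-1}w_{k-q}\,\dd W_q+O(\eps).
\]
When $k-q$ is slow, this is the noise in \eqref{red}. Otherwise it is linear in $w_{\rm f}-\zeta$, because $c$ vanishes between modes of equal length. Differentiating these identities gives the last claim.
\end{proof}

\subsection{The cellular flow}
\begin{lemma}\label{cell}
On $[-2T,1]$ we have $|a_2|,|b_2|\prec1$, and w.o.p.
\[
\big||a_1|^2/R-1\big|+\big||b_1|^2/R-1\big|\le R^{-1/10},\qquad\sum_{n\ge3}n^2(|a_n|^2+|b_n|^2)\le R^{-10}.
\]
\end{lemma}
\begin{proof}
All processes are stopped if the bounds of Lemma \ref{apriori} fail. In the equation for $\sum_{n\ge3}(|a_n|^2+|b_n|^2)$ the quartic terms are nonpositive. Indeed, modes $m\le2$ only damp, and a pair $n,m\ge3$ contributes $-4(n^2-m^2)(m^{-4}-n^{-4})|a_n|^2|b_m|^2$. So this sum is $O(\eps R^C)$ after time $-3T$. Interpolation with Lemma \ref{apriori} gives the last bound.

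By symmetry it suffices to treat $x=|b_1|^2/R$ and $y=|a_2|^2$. Up to negligible errors,
\[
\dd x=2x(-1+\tfrac38y)\dd t+\dd\mathcal R,\qquad
\dd y=\big(32R-(8+O(\kappa)+12Rx)y\big)\dd t+8\sqrt R\,\Re(\bar a_2\dd W_2^a).
\]
The drift and the quadratic variation rate of $\mathcal R$ are $\prec\kappa$. The product $xy$ cancels from the equation for $X=x+y/(16R)$:
\begin{equation}\label{X}
\dd X=\Big(2-2X-\frac{(3+O(\kappa))y}{8R}\Big)\dd t+\dd\mathcal R+\frac{\Re(\bar a_2\dd W_2^a)}{2\sqrt R}.
\end{equation}

We first show that $x$ reaches $1/2$. The noise on $b_1$ is conformal with rate at least $R^{-2}$. By It\^o's formula, $\log(|b_1|^2+R^{-20})$ therefore has drift at least $\frac34y-2-o(1)$. (Where $|b_1|^2\le R^{-17}$, the It\^o correction dominates the effect of the regularization.) This function is $O(\log R)$. If $\tau$ is the time needed to reach $x\ge1/2$, the equation for $y$ gives $\E\int_0^\tau y\ge5\E\tau-R^\delta$ for any $\delta>0$. Hence $\E\tau\lesssim R^\delta$, from any starting time. Repeating this estimate, w.o.p.\ $x$ reaches $1/2$ within time $T/2$.

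While $x\ge1/4$, the mode $a_2$ is damped at rate at least $R$, so $y\prec1$ after time $R^{-1/2}$. During that time $x$ stays above $0.4$ w.o.p. From then on $|X-x|\prec R^{-1}$, and \eqref{X} gives $|X-1|\prec e^{-2t}+\sqrt\kappa$, where $t$ is the elapsed time. The stochastic error in this bound is $\prec\sqrt\kappa$, so $x$ never returns to $1/4$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{aniso}}
Write $\delta a_1=a_1(\rho_1+i\vartheta_1)$ and $\delta b_1=b_1(\rho_2+i\vartheta_2)$. Thus $\vartheta$ measures the displacement of the cellular flow. Let $X'$ be $X$ with $a$ and $b$ exchanged, and put $E=\sum_{n\ge2}(|\delta a_n|^2+|\delta b_n|^2)$. Define
\[
\cT=|\delta X|+|\delta X'|+R^{-3/4}E^{1/2}+R^{-C_1}|\xi|_{30},\qquad\cN=|\vartheta|+\cT .
\]
By Lemma \ref{cell}, $|\rho|\lesssim\cN$.

\begin{lemma}\label{block}
Let $C_1$ be large. For each adapted tangent solution and each interval of length at most one in $[-2T,1]$, w.o.p.
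\[
|\vartheta_t-\vartheta_0|\le R^{-1/9}\cN_0,\qquad\cT_t\le e^{-t}\cT_0+R^{-1/9}\cN_0 ,
\]
where $t$ is measured from the start of the interval.
\end{lemma}
\begin{proof}
Normalize $\cN_0=1$ and stop when $\cN=2$. Then $|\xi_{\rm s}|_0\lesssim R^{3/4}$, so \eqref{tanH} handles the last term of $\cT$. It also gives $\int|\xi_{\rm f}|_{30}^2\le\eps^2R^C$, so the errors in Lemma \ref{axes} are negligible.

For $n\ge2$ the damping rate of $\delta a_n$ is at least $cRn^2$, and its source is $\prec n^2|a_n|(R|\rho|+E^{1/2})$. The same holds for $\delta b_n$. Hence $E_t^{1/2}\le e^{-cRt}E_0^{1/2}+R^\delta$, and $\int E\lesssim R^{1/2}$.

Linearizing \eqref{X}, the drift of $\delta X$ is $-2\delta X$ plus a term $\prec R^{-1/4}$. Its total quadratic variation is $\prec\kappa+R^{-1}\int E\lesssim\kappa$. The same holds for $\delta X'$.

Finally, $\log a_1$ and $\log b_1$ have real drift, so $\vartheta$ has no drift. With $\vartheta_\pm=\vartheta_1\pm\vartheta_2$, and up to a diffusion coefficient $O(R^{-3/2}\cN)$,
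\begin{equation}\label{phase}
\begin{aligned}
\dd\vartheta_1&=\sqrt\kappa\,\Im\Big[-\frac{\bar b_1}{a_1}(\rho_2-\rho_1-i\vartheta_+)\dd W_++\frac{b_1}{a_1}(\rho_2-\rho_1-i\vartheta_-)\dd W_-\Big],\\
\dd\vartheta_2&=\sqrt\kappa\,\Im\Big[\frac{\bar a_1}{b_1}(\rho_1-\rho_2-i\vartheta_+)\dd W_+-\frac{a_1}{b_1}(\rho_1-\rho_2+i\vartheta_-)\dd\overline{W_-}\Big].
\end{aligned}
\end{equation}
All the martingales above are thus $\prec R^{-1/8}$. This proves the estimates, and shows that $\cN$ does not reach $2$.
\end{proof}

Consider the cone $\mathcal C=\{\cT\le R^{-1/10}|\vartheta|\}$. By Lemma \ref{block}, w.o.p.\ a unit time step preserves $\mathcal C$, and it halves $\cT$ for a vector outside $\mathcal C$. Over $T$ steps, $\cN$ grows by at most a bounded factor. A vector in $\mathcal C$, such as a phase rotation of $w_{(1,0)}$, keeps half of $|\vartheta|$.

\emph{Step 1: $\xi_0\in\mathcal C$ w.o.p.} We apply Lemma \ref{key} on $[-T,0]$. The preceding paragraph gives $\|\cJ_{-T,0}\|\ge\eps^C$. To bound all the $\|\cJ_{t,t'}\|$, apply Lemma \ref{block} to every Fourier mode below $\eps^{-C'}$, started on a time grid of mesh $\eps^C$. For $C'$ large, smoothing shows that the part of one mesh step landing above $\eps^{-C'}$ has norm at most $1/2$. The supremum $m$ of the norms started on the grid therefore satisfies $m\le\eps^{-C''}+m/2$.

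Given $q$, Proposition \ref{crude} and Lemma \ref{key} now give $|\xi_0|_{-2}\ge\eps^{C_q}|\xi_{-T}|_{-2}$ outside probability $O(\eps^q)$. A vector that stayed outside $\mathcal C$ would have decayed by $2^{-T}\eps^{-C}$, which is smaller. This proves the claim.

\emph{Step 2: growth in the cone.} In $\mathcal C$ we have $|\rho|\lesssim R^{-1/10}|\vartheta|$, and $|a_1/b_1|=1+O(R^{-1/10})$. Up to relative errors $O(R^{-1/10})$, the system \eqref{phase} becomes
\[
\dd\vartheta_-=2\sqrt\kappa\,\vartheta_+\dd B_+,\qquad\dd\vartheta_+=2\sqrt\kappa\,\vartheta_-\dd B_- ,
\]
with independent real Brownian motions $B_\pm$. Let $\Sigma=\vartheta_+^4+\vartheta_-^4$ and $\Pi=\vartheta_+^2\vartheta_-^2$, so that $0\le\Pi\le\Sigma/2$. For this system It\^o's formula shows that $F=\frac14\log(\Sigma+\Pi)$ has drift
\[
\kappa\,\frac{(\Sigma+4\Pi)(\Sigma-\Pi)}{(\Sigma+\Pi)^2}\ge\frac{2\kappa}3 .
\]

Define $F_t$ by this formula when $\xi_t\in\mathcal C$ and the bounds of Lemmas \ref{apriori} and \ref{cell} hold at time $t$. Otherwise put $F_t=\log|\xi_t|_{-2}$. Then $F_t-\log|\xi_t|_{-2}$ is stationary and $O(\log R)$, so $\chi=\E(F_1-F_0)$.

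Apply It\^o's formula on $[0,1]$, stopped at the first failure of the estimates above. This contributes at least $(\frac23-o(1))\kappa$. Failure has probability smaller than any power of $\eps$, while $\E(F_1-F_0)^2\le\eps^{-C}$ by Proposition \ref{crude}. Hence $\chi\ge\kappa/2$. \qed

\section{Global stability of small-scale shear noise}\label{s:global}

We now begin the proof of Proposition \ref{step}. Rotate coordinates so that $n=\be_2$. Let $\gamma=Q/|k|^2$ and $\bar\gamma=Q(\be_2)$. By evenness,
\begin{equation}\label{taylor}
\gamma(l\be_2+k)=\bar\gamma(l^2+2lk_2)+O(|k|^2).
\end{equation}

We choose a small $\beta>0$, then a large $p$, both depending only on $\alpha$, and then $s_0$. In exponents, $C$ is independent of these choices, while $O(1)$ may depend on $p$. An event is \emph{likely} if it fails with probability $O(K^{-p})$. Let $K\to\infty$ with $K\be_2$ in the dual lattice, and put
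\[
J=\lfloor\beta\log_{16}K\rfloor,\qquad K_j=16^jK\quad(0\le j<J),\qquad E_j=e^{iK_jx_2},\qquad\gamma_j=\bar\gamma K_j^2,\qquad\eta^2=\bar\gamma s/J .
\]
The spectrum $\sigma^K$ is obtained by adding the independent noise $\sum_j\sqrt{\gamma_j}\,\eta\,\nabla^\perp(E_j\dd W_j+\cc)$. The resulting system has size at most $K^C$. The added noise alone has the stationary shear solution
\[
U=\nabla^\perp\sum_j(z_jE_j+\cc),\qquad\dd z_j=-\gamma_jz_j\dd t+\sqrt{\gamma_j}\,\eta\,\dd W_j,\qquad\E|z_j|^2=\eta^2 .
\]

Let $\cS(t,t')$ be the propagator from $t'$ to $t$ of the linearization about $U$. It preserves each \emph{class} $k+K\Z\be_2$. In vorticity variables it couples $k$ to $k+l\be_2$, where $l=\pm K_j$, with a coefficient of modulus
\begin{equation}\label{couple}
|k_1l(1-l^2/|k|^2)z_j| .
\end{equation}
Set $\br k=1+\operatorname{dist}(k,K\Z\be_2)$ and $\|f\|_r=\sum_k\br k^r|f_k|$. Then $\|fh\|_r\lesssim\|f\|_r\|h\|_0+\|f\|_0\|h\|_r$. Let $u$ be a stationary solution, $u'=u-U$ and $T=\log^2K$.

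\begin{proposition}\label{global}
If $s_0$ is small, the following are likely.

\emph{(a)} There is a time $t_0\in[-T-1,-T]$ with $\|u'(t_0)\|_0\le K^{C\beta}$.

\emph{(b)} For all $k$ and $-2T\le t'<t\le T$, with $\tau=t-t'$,
\begin{equation}\label{lin}
\|\cS(t,t')e_k\|_0\le K^{C\beta}\min\big(1,|k|^{-1}\tau^{-1/2}\big)e^{-c\br k^2\tau}.
\end{equation}
\end{proposition}

\subsection{A shear pattern carried by the flow}
The energy of $u-U$ is not a useful quantity, because large scales sweep the small ones. We compare $u$ with a swept version of $U$ instead. Let $\Pi_j$ be a smooth low-pass multiplier, equal to one for $|k|\le K_j/16$ and supported in $|k|\le K_j/8$. Starting from $A_j=z_j$ at time $-2T$, solve
\begin{equation}\label{A}
\begin{gathered}
\dd A_j+(v\cdot\nabla+iK_ju_2+\gamma_j-\Delta)A_j\,\dd t=\sqrt{\gamma_j}\,\eta\,\dd W_j,\\
\tilde A_j=\Pi_jA_j,\qquad\Psi=\sum_j(\tilde A_jE_j+\cc),\qquad Z=\nabla^\perp\Psi,\qquad v=u-Z .
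\end{gathered}
\end{equation}
The $L^2$ norms of the $A_j$ obey a closed energy estimate, and they control $Z$. Hence this system is globally well posed, with moments of $|A_j|_4$ polynomial in $K$. Put
\[
S=\sum_j|A_j|^2,\qquad\cG^2=\sum_j\big(K_j^2|\nabla A_j|_0^2+|\nabla^2A_j|_0^2\big),\qquad\cD^2=|\nabla v|_0^2+\cG^2 .
\]
The next lemma is the reason for spreading the noise over $J\sim\log K$ scales.

\begin{lemma}\label{sup}
Given $\varrho>0$, if $s_0$ is small then likely $S\le\varrho$ and $\sum_j|z_j|^2\le\varrho$ on $[-2T,T]\times\T^2$.
\end{lemma}
\begin{proof}
Consider the volume-preserving flow of $\dd X=v\,\dd t+\sqrt2\,\dd B$, with $B$ an independent Brownian motion. Along each trajectory solve
\[
\dd\hat A_j=-(\gamma_j+iK_ju_2(X))\hat A_j\dd t+\sqrt{\gamma_j}\,\eta\,\dd W_j .
\]
Then $A_j$ is the average over $B$ of $\hat A_j\circ X_t^{-1}$, as in \cite{CI}. Adapted rotations preserve the law of the $W_j$, so $(|\hat A_j|)_j$ has the law of $(|z_j|)_j$. By Jensen's inequality and preservation of volume,
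\[
\E\int e^{S/2\eta^2}\dd x\le(2\pi)^22^J .
\]
Except with probability $K^{-p}$, the function $S$ is H\"older continuous with constant $K^{O(1)}$. If it exceeds $\varrho$ somewhere, it then exceeds $\varrho/2$ on a space-time set of measure $K^{-O(1)}$. This has probability at most $K^{O(1)}\exp(-\varrho J/4\bar\gamma s)$, which is at most $K^{-p}$ for small $s$. The same argument applies to $z$.
\end{proof}

\subsection{The energy inequality}
\begin{lemma}\label{stress}
While $S\le\varrho\le1$, for divergence-free $\phi$ the drift of $\br{v,\phi}$ is
\[
\int v\otimes v:\nabla\phi-\br{\Gamma v,\phi}+2\sum_jK_j^2\int|A_j|^2\partial_1\phi_1+O\big((\cG+\sqrt\varrho\,|\nabla v|_0)|\nabla\phi|_0\big).
\]
\end{lemma}
\begin{proof}
We use three facts. Let $k_j$ denote rapidly decaying positive kernels at scale $1/K_j$, let $F_j=k_j*|A_j|$, and let $\mathcal M$ be the maximal function. Note that $|\nabla^m\tilde A_j|\lesssim K_j^mF_j\lesssim K_j^m\sqrt\varrho$.

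(i) If $f_j$ are smooth low-pass projections of $f$ at frequency $O(K_j)$, then
\[
\sum_j|F_jf_j|_0^2\lesssim\sum_j\int|A_j|^2\,k_j*|f_j|^2\lesssim\int S(\mathcal Mf)^2\lesssim\varrho|f|_0^2 .
\]

(ii) The square function bound on the Hardy space $\mathcal H^1$ gives $|\int\Psi h|\lesssim\sqrt\varrho\,\|h\|_{\mathcal H^1}$. By \cite{CLMS}, $\|\nabla^\perp f\cdot\nabla h\|_{\mathcal H^1}\lesssim|\nabla f|_0|\nabla h|_0$. Hence $|\int f\,Z\cdot\nabla h|\lesssim\sqrt\varrho\,|\nabla f|_0|\nabla h|_0$.

(iii) If $|f_j|\lesssim\min(\sqrt\varrho K_j,G/K_j)$ pointwise, then $(\sum_j|f_j|)^2\lesssim\sqrt\varrho\,G$. In particular $|(\sum_j|\nabla\tilde A_j|)^2|_0\lesssim\sqrt\varrho\,\cG$. Also $|\nabla Z_2|_0\lesssim\cG$ by orthogonality.

Write $\phi=\nabla^\perp\varphi$, so that $\br{Z,\phi}=-\br{\Psi,\Delta\varphi}$. By \eqref{taylor} and orthogonality, the damping terms in \eqref{A} differ from $\Gamma\Psi$ by $O(\cG)$ in $L^2$. The transport terms contribute to $-\partial_t\Psi$ the quantity
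\[
v\cdot\nabla\Psi-Z_1Z_2+O\Big(|Z_2|\sum_j|\nabla\tilde A_j|\Big)+\sum_j(E_jT_j+\cc),\qquad T_j=[\Pi_j,v\cdot\nabla+iK_ju_2]A_j .
\]
The third term is acceptable by (iii).

\emph{Commutators.} Since $\operatorname{div}v=0$, each $T_j$ is a sum of terms
\[
\int\kappa_j(x-x')(f(x')-f(x))A_j(x')\dd x',\qquad f\in\{v_1,v_2,u_2\}.
\]
Here $|\kappa_j|\lesssim K_jk_j$ and $\kappa_j$ has spectrum in $|k|\le K_j/8$. Split $f=f_{\le j}+f_{>j}$ at frequency $K_j/8$.

The part with $f_{\le j}$ has spectrum in $|k|\le K_j/4$ and is bounded by $k_j*(|A_j|\mathcal M\nabla f)$. The term $\kappa_j*(f_{>j}A_j)$ is also band-limited, and $\sum_jK_j^2|f_{>j}|_0^2\lesssim|\nabla f|_0^2$. By orthogonality, both contribute $O(\sqrt\varrho\,|\nabla f|_0)$ in $L^2$.

In the remaining term $E_jf_{>j}(\kappa_j*A_j)$, split $f_{>j}$ into pieces at frequency $2^iK_j$. For each large $i$ the terms are almost orthogonal in $j$ and carry a factor $2^{-i}$. For bounded $i$ they pair only with low-pass projections of $\Delta\varphi$, and (i) applies. As $|\nabla u_2|_0\lesssim\cD$, the commutators are acceptable.

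\emph{Terms linear in $Z$.} We have $\nabla^\perp(v\cdot\nabla\Psi)=v\cdot\nabla Z-Z\cdot\nabla v$. Therefore
\[
\int(v\otimes Z+Z\otimes v):\nabla\phi-\br{v\cdot\nabla\Psi,\Delta\varphi}=-2\br{Z\cdot\nabla v,\phi},
\]
which is acceptable by (ii).

\emph{Terms quadratic in $Z$.} Since $\Delta\varphi=\partial_1\phi_2-\partial_2\phi_1$,
\[
\int Z\otimes Z:\nabla\phi+\int Z_1Z_2\Delta\varphi=\int Z_1^2\partial_1\phi_1+2\int Z_2\,Z\cdot\nabla\phi_2-\int Z_2^2\partial_2\phi_2 .
\]
The last two terms are acceptable by (ii) and (iii). For the first, write $Z_1=\sum_j\mathsf z_j$, where
\[
\mathsf z_j=-(\mathsf b_jE_j+\cc),\qquad\mathsf b_j=(iK_j+\partial_2)\tilde A_j .
\]
Then $|\mathsf z_j|\lesssim K_jF_j$ and $\sum_j|\partial_1\mathsf b_j|_0^2\lesssim\cG^2$.

The products $\mathsf z_j\sum_{i<j}\mathsf z_i$ and $\mathsf b_j^2E_j^2$ have spectrum in $|k|\sim K_j$. Integrate by parts in $x_1$. If the derivative falls on a factor with index $j$, bound the other factor by $C\sqrt\varrho K_j$. Otherwise apply (i) to $f=\partial_1Z_1$. In both cases the total is $O(\sqrt\varrho\,\cG|\nabla\phi|_0)$.

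This leaves $2\sum_j|\mathsf b_j|^2$. The differences $r_j=\mathsf b_j-iK_jA_j$ satisfy $|r_j|\lesssim\sqrt\varrho K_j$ and $\sum_jK_j^2|r_j|_0^2\lesssim\cG^2$. By Cauchy--Schwarz and (iii), replacing $|\mathsf b_j|^2$ by $K_j^2|A_j|^2$ costs $O(\sqrt\varrho\,\cG)$ in $L^2$.
\end{proof}

The stress that remains is large, but it is nearly a time derivative. To remove it, set
\[
Y=-\bar\gamma^{-1}\cP(\be_1\partial_1S),\qquad w=v+Y,\qquad\cE=|w|_0^2+\lambda\sum_j|\nabla A_j|_0^2 .
\]

\begin{lemma}\label{energy}
For $\lambda$ large and then $\varrho$ small, while $S\le\varrho$,
\[
\dd\cE+c\cD^2\dd t\le C\dd t+\dd\mathfrak m,\qquad\dd\br{\mathfrak m}\lesssim\cE(1+\eta^2\cD^2)\dd t .
\]
The two terms not involving $\cD$ come only from the noise $\sigma$.
\end{lemma}
\begin{proof}
The vector-valued Gagliardo--Nirenberg inequality gives $|\sum_j|\nabla A_j|^2|_0\lesssim\sqrt\varrho\,\cG$. Hence $|\nabla Y|_0\lesssim\sqrt\varrho\,\cG$. Differentiating \eqref{A} removes the noise, and we obtain
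\[
\frac{\dd}{\dd t}\sum_j|\nabla A_j|_0^2+c\cG^2\lesssim\sqrt\varrho\,(|\nabla v|_0+|\nabla u_2|_0)\cG\lesssim\sqrt\varrho\,\cD\cG .
\]
By It\^o's formula,
\[
\dd S=\Big(-v\cdot\nabla S+\Delta S-2\sum_j|\nabla A_j|^2-2\sum_j\gamma_j(|A_j|^2-\eta^2)\Big)\dd t+2\eta\sum_j\sqrt{\gamma_j}\,\Re(\bar A_j\dd W_j).
\]
In the equation for $w$, the last drift term cancels the stress of Lemma \ref{stress}. The second and third are $O(\sqrt\varrho\,\cG)$ in $L^2$.

Test the equation with $w$, and let $\pi=\Delta^{-1}\partial_1^2S$. The transport terms combine to
\[
-\br{v\cdot\nabla v,w}+\bar\gamma^{-1}\br{\partial_1(v\cdot\nabla S),w_1}
=\bar\gamma^{-1}\Big(-\int S\,\partial_1v\cdot\nabla w_1+\sum_i\int\pi\,\partial_iv\cdot\nabla w_i\Big).
\]
Since $\|\pi\|_{\rm BMO}\lesssim\varrho$, this is $O(\varrho|\nabla v|_0|\nabla w|_0)$ by \cite{CLMS}. The noise in $Y$ gives an It\^o correction $O(\eta^2\cG^2)$ and a martingale with rate $O(\eta^2|w|_0^2\cG^2)$. So the drift of $|w|_0^2$ is at most $-c|\nabla v|_0^2+C\cG^2+C$. Adding $\lambda$ times the first inequality proves the lemma.
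\end{proof}

\subsection{Proof of Proposition \ref{global}}\label{s:proofglobal}
We stop all processes when a bound in Lemma \ref{sup} fails. First note that \eqref{A} gives
\begin{equation}\label{Az}
\tfrac{\dd}{\dd t}|A_j-z_j|_0\le-\gamma_j|A_j-z_j|_0+K_j|z_j||u_2|_0,\qquad|u_2|_0\lesssim\cE^{1/2}.
\end{equation}

(a) We have $\cE\lesssim\cD^2$ and $\eta\to0$. For any fixed $q$, the drift of $\cE^q$ is therefore at most $C_q-cq\cE^q$. The initial moments are polynomial in $K$, so $\sup\cE$ has bounded moments on $[-T-2,-T]$. By the Burkholder--Davis--Gundy inequality, so does $\int\cD^2$. Thus it is likely that $\cE\le K^\beta$ on this interval and that $\cD(t_0)\le K^\beta$ for some $t_0\in[-T-1,-T]$.

At $t_0$, \eqref{Az} gives $K_j|A_j-z_j|_0\lesssim K^\beta$. Also $K_j|\nabla A_j|_0+|\nabla v|_0\lesssim K^\beta$. Up to frequency $K^{O(1)}$, the $\ell^1$ norm of the Fourier coefficients is at most $C\sqrt{\log K}$ times the $H^1$ norm. Higher frequencies are negligible by \eqref{mom}. Since $u'=v+Z-U$, this proves (a).

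(b) If $k_1=0$, then $\cS$ acts as $e^{-\tau\Gamma}$. Otherwise remove the noise $\sigma$ and apply Lemma \ref{energy} at time $t'$ to the data $u=U+h\xi$, $A_j=z_j$, letting $h\to0$. If $\xi$ lies in the classes of $\pm k$, so do all the linearized variables, and then $\cD^2\gtrsim\br k^2\cE$. Hence $e^{cq\br k^2\tau}\cE^q$ is a local supermartingale for the linearized system. Its maximal inequality and the linearization of \eqref{Az} show that
\begin{equation}\label{L2}
\sup_te^{c\br k^2\tau}|\cS(t,t')e_k|_0\le K^{C\beta}
\end{equation}
in every fixed $L^q(\Pb)$. Let $L=K^{1+2\beta}$. For $|k|\le L$, the derivative in $t'$ satisfies the same bound up to a factor $K^C$. Take $q$ large. By Kolmogorov's criterion and a union bound, it is then likely that \eqref{L2} holds for all $t'$ and all $|k|\le L$.

Now divide each class into \emph{lower} and \emph{upper} modes, with $C_2$ a large constant. If $\br k\le K^{1-C_2\beta}$, the only lower mode is the one with $|k_2|<K/2$. Otherwise the lower modes are those of length at most $L$. A class has at most $K^{C\beta}$ lower modes, each of length at most $K^{C\beta}\br k$.

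By \eqref{couple}, the coupling among upper modes is a small perturbation of their damping in both cases. So the evolution restricted to upper modes obeys the usual heat bounds in $\|\cdot\|_0$. Its decay rate is at least $cK^2$ in the first case and $c\max(L,\br k)^2$ in the second. In particular, upper modes driven by lower ones are at most $K^{C\beta}$ times as large. Together with \eqref{L2}, this proves \eqref{lin} for lower $k$.

For upper $k$, subtract the restricted evolution. By \eqref{couple}, the remainder is driven through the lower modes by a force whose time integral is at most $K^{C\beta}\br k/|k|$. The case already proved now gives \eqref{lin}. \qed

\section{Verifying the eddy viscosity limit}\label{s:limit}

Fix $r=50$, and let $V$ be the part of $u$ with $|k_2|<K/2$. We work on the likely events of Section \ref{s:global}.

\subsection{Slaving of the small scales}
\begin{lemma}\label{slave}
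Let $K^\beta\le\mu\le K^c$ with $c$ small. The following are likely. If $\|u'\|_0\le\mu$ on $[t_0,t]$, then
\begin{equation}\label{sl1}
\|u'(t)\|_r\le\mu^C\big(1+e^{-\mu(t-t_0)}\|u'(t_0)\|_r\big).
\end{equation}
If $\|u'\|_r\le\mu$ there, then
\begin{equation}\label{sl2}
\|\xi_t\|_r\le\mu^C\Big(e^{-\mu(t-t_0)}\|\xi_{t_0}\|_r+\sup_{t_0\le t'\le t}e^{-\mu(t-t')}|\xi_{t'}|_{-2}\Big).
\end{equation}
If $\|u'(t_0)\|_0\le\mu$, then $1+\|u'\|_0$ and $\|\xi\|_0$ grow by at most a factor $K^{C\beta}$ during time $\mu^{-C}$.
\end{lemma}
\begin{proof}
Use Duhamel's formula for $\cS$, with source $2B(u',\xi)$. The last claim for $\xi$ is immediate from \eqref{lin}. For \eqref{sl2}, let $m$ be the supremum of $e^{-\mu(t-t')}\|\xi_{t'}\|_r$ and let $N=\mu^C$.

In classes with $\br k>N$, \eqref{lin} bounds the Duhamel term by $K^{C\beta}\mu m/N\le m/4$. In the other classes, the lower modes are bounded by $N^{r+4}|\xi|_{-2}$. The upper modes there are at most $K^{C\beta}$ times the lower ones, plus $O(\mu m/K)$ and a decaying initial term. Absorbing $m$ gives \eqref{sl2}.

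For $u'$, first subtract the stochastic convolution of $\cS$ with the noise $\sigma$. Given $U$, this process is Gaussian. Its lower modes are estimated by \eqref{lin}, and its upper modes as in Section \ref{s:proofglobal}, so its $\|\cdot\|_r$ norm is likely at most $K^{C\beta}$. Now repeat the argument, using $\|u'\otimes u'\|_r\lesssim\|u'\|_0\|u'\|_r$.
\end{proof}

\subsection{The large-scale equation}
Let $m(k)=k_1^2k_2/|k|^2$, and let $y_j$ be the stationary solution of $\dot y_j=\gamma_j(z_j-y_j)$. Put
\[
\dd M=2\eta\bar\gamma^{-3/2}\sum_j\Re(i\bar y_j\dd W_j).
\]
Then $M$ is independent of the noise $\sigma$. Its quadratic variation has mean rate $2s^2/(\bar\gamma J)$, which tends to zero, and is bounded on the event of Lemma \ref{sup}. The \emph{reference system} is the system twisted by $M$ with spectrum $\sigma$ and symbol
\[
Q^s/|k|^2-s^2m^2/(\bar\gamma J).
\]

\begin{lemma}\label{reduce}
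Suppose $\|u'\|_r\le K^{1/100}$ on an interval between two stopping times in $[-2T,T]$. Then likely $e^{-iMm(D)}V$ is within $K^{-1/2}$ in $H^{32}$ of a solution of the reference system with an extra force of size $K^{-1/2}$ in $L^2_tH^{30}$. The same holds for the corresponding part of an adapted tangent solution, with errors multiplied by $\sup\|\xi\|_r$.
\end{lemma}
\begin{proof}
Expand the stream function of $u$ as $\sum_{l\in K\Z}\Phi_l(x)e^{ilx_2}$, where $\Phi_l$ has spectrum in $|k_2|\le K/2$. For $l=K_j$, write $\Phi_l=z_j+\varphi_j$. Below, $O(K^{-a})$ is measured in $L^2$ in time, with values in $\|\cdot\|_{r'}$ for some $r'\ge40$. It ignores factors $K^{C\beta}$ and a fixed power, at most $20$, of $1+\sup\|u'\|_r$. The weights make aliasing between bands negligible, and they bound all Taylor remainders in $k/K$. Initial layers have length $O(K^{-2})$ and are included in these bounds.

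We have $\varphi_j=O(K^{-1})$. A band $l\notin\{0,\pm K_j\}$ is not driven by $B(U,V)$. By \eqref{couple} and Duhamel's formula, its velocity is $O(K^{-1})$. No $K_j$ is a sum of two of the numbers $\pm K_i$. Using \eqref{taylor}, the vorticity equation in the band $K_j$ thus gives
\begin{equation}\label{band}
\dd\Phi_{K_j}=\big(-(\gamma_j+iK_jV_2)\Phi_{K_j}+2i\bar\gamma K_j\partial_2\varphi_j+2z_j\partial_2V_2+O(K^{-1})\big)\dd t+\sqrt{\gamma_j}\,\eta\,\dd W_j .
\end{equation}
The term $2z_j\partial_2V_2$ comes from commuting $V_2$ with the inverse Laplacian. Since $V$ has drift $O(K)$ and diffusion $O(1)$, it follows that
\begin{equation}\label{first}
\varphi_j=-iV_2y_j/(\bar\gamma K_j)+O(K^{-2}).
\end{equation}

The field $V$ solves \eqref{sys} with the extra force $-\cP\operatorname{div}\mathsf R$, where, up to $O(K^{-1})$,
\[
\mathsf R_{11}=2\sum_j\big(K_j^2|\Phi_{K_j}|^2+2K_j\Im(\bar z_j\partial_2\varphi_j)\big),\qquad
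\mathsf R_{12}=-2\sum_jK_j\Im(\bar z_j\partial_1\varphi_j),\qquad\mathsf R_{22}=0 .
\]
Apply It\^o's formula to $|\Phi_{K_j}|^2$ using \eqref{band}. The sweeping term $iK_jV_2$ drops out, and the term $2i\bar\gamma K_j\partial_2\varphi_j$ cancels the second summand of $\mathsf R_{11}$. Discard spatial constants, as well as the differential of $|\Phi_{K_j}|^2-|z_j|^2=O(K^{-1})$. Then \eqref{first} gives
\[
\mathsf R_{11}\dd t=\frac4{\bar\gamma}\sum_j|z_j|^2\,\partial_2V_2\,\dd t+V_2\,\dd M,\qquad
\mathsf R_{12}=\frac2{\bar\gamma}\sum_j\Re(\bar z_jy_j)\,\partial_1V_2 ,
\]
with drift and diffusion errors $O(K^{-1})$. Note that $-\cP(\be_1\partial_1V_2)=im(D)V$.

The coefficients in these formulas, and the rate of $\br M$, are quadratic in Gaussian processes with correlation time $O(K^{-2})$. Their centered time integrals are therefore likely $O(K^{-1})$. By the last step, $V$ is a semimartingale with coefficients $O(1)$, plus a process of size $O(K^{-1})$. Integration by parts then lets us replace these coefficients by their means.

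Since $\E|z_j|^2=\eta^2$ and $\E\bar z_jy_j=\eta^2/2$, the mean stresses are $\mathsf R_{11}=4s\,\partial_2V_2$ and $\mathsf R_{12}=s\,\partial_1V_2$. They add $sk_1^2(5k_2^2-k_1^2)/|k|^2$ to $\gamma$, which gives $Q^s/|k|^2$. Conjugating by $e^{-iMm(D)}$ removes the $\dd M$ term and produces the correction $-s^2m^2/(\bar\gamma J)$. The small martingales and total differentials form the stated $H^{32}$ error.

Every step above is an algebraic identity, a bound on absolute values of Fourier coefficients, or a martingale inequality. So the argument applies equally to $u+h\xi$ with $h^2=0$. The coefficient of $h$ gives the claim for $\xi$.
\end{proof}

\begin{lemma}\label{base}
It is likely that $\|u'\|_r\le K^{C\beta}$ on $[-3,3]$. For every $q$,
\[
\Pb\Big(\sup_{[-3,3]}|V|_{30}>A\Big)\le C_qA^{-q}+O(K^{-p}).
\]
\end{lemma}
\begin{proof}
Start at the first time $t_0$ given by Proposition \ref{global}(a). Use the last claim of Lemma \ref{slave}, and then \eqref{sl1} with a larger $\mu=K^{C\beta}$. This gives $\|u'(t_1)\|_r\le Y_1=K^{C\beta}$ at a slightly later time $t_1$.

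Let $Y_2=K^{C'\beta}$ with $C'$ large, and stop when $\|u'\|_0=Y_2$. Until then, \eqref{sl1} gives $\|u'\|_r\le Y_2^C\le K^{1/100}$, so Lemma \ref{reduce} applies. The estimate \eqref{mom} for the reference system tolerates the small extra force. Hence likely $|V|_{30}\le Y_1^C$.

Duhamel's formula for the other bands, together with \eqref{couple}, now gives
\[
\|u'\|_0\le K^{C\beta}(Y_1+\sup|V|_2)+K^{-1/2}<Y_2 .
\]
So the stopping does not occur. Since $e^{-cT}Y_1^C\to0$, the tail bound also follows from \eqref{mom}.
\end{proof}

\subsection{Proof of Proposition \ref{step}}
Fix a stationary projective solution for $(Q,\sigma^K)$, and define $\Lambda$ using the reference symbol. Let $x_*=K^\delta$, where $\delta$ is a small constant depending only on $\alpha$, and take $\beta\ll\delta$. Call $\xi$ \emph{$x$-good} if
\[
\Lambda(\xi)\le x,\qquad\|\xi\|_r\le K^{C_3\delta}|\xi|_{-2}.
\]

\emph{Step 1: Lemma \ref{chain} applies to good vectors when $x\le x_*$.} Consider one step of its proof, started from a good vector. Compare $(V,\xi)$ with the exact reference solution having the same large-scale data. Use \eqref{sl2} with $\mu=x_*^4$, Lemma \ref{reduce}, and Gronwall's inequality, whose factor is $O(1)$ over one step. The two tangent vectors then differ by at most $K^{-1/2+C\delta}|\xi_{t_n}|_{-2}$ in $H^{-1}$. For small $\delta$ this is less than the error allowed in Remark \ref{robust}.

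Lemma \ref{key} is applied to the reference solution conditionally on the $W_j$. Lemma \ref{base} and the H\"older tails of $M$ bound the probability of stopping. Each step lasts at least $x_*^{-3}$ and loses at most a factor $x^{5c_0}$. So for $C_3$ large, \eqref{sl2} restores the second goodness condition at all times after the first step. The conclusions of Lemma \ref{chain} therefore hold outside probability $C_qx^{-q}+O(K^{1-p})$, and $\xi$ is $x^{7/4}$-good throughout the second half of the unit interval.

\emph{Step 2: every vector becomes good.} Measure time from $-1$, and let $\tau=K^{-C\beta}$ with $C$ large. On $[0,\tau]$, Lemma \ref{slave} and smoothing bound all the $\|\cJ_{t,t'}\|$ by $K^{O(1)}$. By Lemma \ref{reduce} and \eqref{conv}, a lowest Fourier mode keeps a third of its norm. By Proposition \ref{crude}, likely $\Lambda(\xi_0)\le K^{O(1)}$.

Lemma \ref{key}, applied to the full system, now shows that likely
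\[
|\xi_\tau|_{-2}\ge K^{-O(1)}|\xi_0|_{-2}.
\]
Let $\mu=\tau^{-2}$, and let $t$ maximize $e^{\mu t}|\xi_t|_{-2}$ on $[0,\tau]$. Then $t\ge\tau/2$ and $|\xi_t|_{-2}\ge|\xi_\tau|_{-2}$. Apply \eqref{sl2} from time $\tau/4$, at which $\|\xi\|_r\le K^{O(1)}|\xi_0|_{-2}$ by smoothing. This gives $\|\xi_t\|_r\le K^{C\beta}|\xi_t|_{-2}$, so $\xi_t$ is $x_*$-good. Applying Step 1 from the first such time, we find that one unit of time after the start, $\xi$ is $x_*^2$-good outside probability $O(K^{1-p})$.

\emph{Step 3: passage to the limit.} Let $G(x)$ be the probability that $\xi_0$ is not $x$-good. By stationarity and Steps 1 and 2,
\[
G(x^{7/4})\le G(x^2)+C_qx^{-q}+O(K^{1-p})\quad(x\le x_*),\qquad G(x_*^2)=O(K^{1-p}).
\]
Hence $G(x)\lesssim_qx^{-q}+K^{2-p}$ for $x\le x_*^2$. For $D=\log(|\xi_1|_{-2}/|\xi_0|_{-2})$, Step 1 then gives
\[
\Pb(|D|>x^4)\lesssim_qx^{-q}+K^{2-p}\qquad(x\le x_*).
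\]
Proposition \ref{crude} gives $\E D^4\le K^C$. Taking $p$ and $q$ large, we conclude that $\E D^2$ is bounded uniformly in $K$.

By these bounds and Lemma \ref{base}, the laws of $(V_0,\xi_0/|\xi_0|_{-2})$ are tight in $H^{10}\times H^{-2}$. Outside an event of arbitrarily small probability, Lemma \ref{reduce} and Gronwall's inequality compare $(V,\xi)$ with the reference solution on all of $[0,1]$, with error tending to zero. Moreover $M\to0$ in probability, and the reference symbol tends to $Q^s/|k|^2$. Every limit law is therefore that of a stationary projective solution for $(Q^s,\sigma)$. By uniform integrability, $\E D$ converges to its value of $\chi$. This proves Proposition \ref{step}, and with it Theorem \ref{main}. \qed

\appendix
\section{A key lemma regarding tangent vectors}\label{s:key}

Let $H^q=2B(e_q,\cdot)$. The first lemma shows that four of these operators connect any two vectors.

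\begin{lemma}\label{alg}
Suppose $|\xi|_{20},|\phi|_{20}\le\Theta$ and $|\xi|_0,|\phi|_0\ge1/\Theta$, with $\Theta$ large. Then there are $q_1,\dots,q_4$ with $|q_i|\le\Theta^C$ and
\[
|\br{\phi,H^{q_4}H^{q_3}H^{q_2}H^{q_1}\xi}|\ge\Theta^{-C}.
\]
\end{lemma}
\begin{proof}
Let $\omega=\operatorname{curl}\xi$, and write $\br{\phi,\xi}=\int\Phi\omega$. Up to a factor of modulus $|q|$, the operator $H^q$ sends the vorticity mode $k$ to $k+q$ with coefficient $c(k,q)$. Let $n\in\{\be_1,\be_2,\be_1+\be_2\}$, let $\lambda$ be a large integer, and put $m=k+a$. By \eqref{coef},
\[
\lambda\,c(k,\lambda n)\,c(k+\lambda n,a-\lambda n)=-\frac{2(k\times n)(n\times m)(n\cdot m)}{|k|^2|n|^4}+O\big(\lambda^{-1}(|k|+|a|)^6\big).
\]
So, after rescaling, $H^{a-\lambda n}H^{\lambda n}$ approximates the operator
\[
\mathcal A_{n,f}\,\omega=\partial_n\partial_{n^\perp}(f\,n\cdot\xi),\qquad f=e^{ia\cdot x}.
\]
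Expanding in Fourier series, it suffices to find $f,f'$ with $C^{30}$ norms at most $\Theta^C$ such that $|\int\Phi\,\mathcal A_{n',f'}\mathcal A_{n,f}\omega|\ge\Theta^{-C}$.

For $f,f'$ with disjoint supports, this integral equals
\[
\pm\iint f'(x)\,\partial_{n'}\partial_{n'^\perp}\Phi(x)\;\mathcal K(x-x')\;f(x')\,n\cdot\xi(x')\,\dd x\,\dd x',\qquad
\mathcal K=\partial_{n'^\perp}\partial_n\partial_{n^\perp}G ,
\]
where $G$ is the Green function of the torus. Choose $n\in\{\be_1,\be_2\}$ so that $|n\cdot\xi|\ge\Theta^{-C}$ on a ball of radius $\Theta^{-C}$. Choose $n'\in\{\be_1,\be_1+\be_2\}$ so that the same holds for $\partial_{n'}\partial_{n'^\perp}\Phi$. This is possible because $\partial_1\partial_2\Phi$ and $(\partial_1^2-\partial_2^2)\Phi$ control $\Delta\Phi$ in $L^2$.

Away from the origin, $\mathcal K=\Re(c\wp')$, where $\wp$ is the Weierstrass function and $c\ne0$. Its gradient has finitely many zeros, each of finite order. So the two balls can be shrunk to disjoint balls of radius $\Theta^{-C}$ on which $|\mathcal K(x-x')|\ge\Theta^{-C}$. Take $f$ and $f'$ to be bump functions on them.
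\end{proof}

\begin{proof}[Proof of Lemma \ref{key}]
Replacing $\Theta$ by a fixed power, we may assume it is large. Normalize $|\xi_0|_{-2}=1$ and let $t_1=\Theta^{-10}$. We choose $N_0$, $N_1$, $1/\tau$ and $1/\vartheta$ in this order, each a large power of the previous one, starting from $\Theta$. Conjugating by a fixed unitary multiplier, we may assume $M_{t_1}=0$.

On $G$, \eqref{conv} and smoothing give $|\xi_{t_1}|_{-2}\ge1/2$ and $|\xi_{t_1}|_{29}\le\Theta^C$. Also on $G$, there is a unit functional $\ell$ on $H^{-2}$ such that $\phi=\cJ_{t_1+4\tau,T}^*\ell$ satisfies $|\phi|_0\ge\Theta^{-C}$. By smoothing, $|\phi|_{20}\le\Theta^C$. Lemma \ref{alg} therefore applies to $\xi_{t_1}$ and $\phi$, and we take $N_0$ larger than the resulting $|q_i|$.

\emph{A small change of the noise.} Let $h_1,\dots,h_4$ be real fields on the modes $|q|\le N_0$, whose coefficients $\mathbf g$ are standard Gaussians independent of everything else. Split $[t_1,t_1+4\tau]$ into four intervals of length $\tau$. On the $i$th, let $h(t)$ be $h_i$ times a smooth bump of integral $\tau$.

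Define $u^{\mathbf g}$ on this window by prescribing its modes below $N_1$ to be those of $u+\vartheta h$. Its higher modes solve the original equation with the original noise. After the window, $u^{\mathbf g}$ is driven by the original noise. Then $u^{\mathbf g}$ solves \eqref{sys} with the extra adapted force
\[
P_{\le N_1}\big[\vartheta(\dot h+\Gamma h)-B(u^{\mathbf g},u^{\mathbf g})+B(u,u)\big].
\]
Switch this force off if its Cameron--Martin norm reaches $\Theta^{-3}$. On $G\cap\{|\mathbf g|\le\Theta N_0\}$ this does not happen, as $\vartheta$ is chosen last. By Girsanov's theorem and Pinsker's inequality, the law of the solution changes by at most $\Theta^{-2}$ in total variation. It is therefore enough to bound $F(\mathbf g)=\ell(\xi_T^{\mathbf g})$ from below.

\emph{Expansion of $F$.} On $G$, the bound on $\cJ$, smoothing and Duhamel's formula control the first six derivatives of the flow after the window by $\Theta^C$, in a neighborhood of radius $\Theta^{-C}$ of $u$. Hence
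\[
F=F_4+O\big(\vartheta^5\tau^{-C}\big),
\]
where $F_4$ is the Taylor polynomial of degree four in $\mathbf g$. Its coefficients depend only on the original noise.

Consider the part of $F_4$ that is linear in each of $h_1,\dots,h_4$. Each $h_i$ enters through an integral over its own interval, and so brings a factor $\vartheta\tau$. The high-mode difference $P_{>N_1}(u^{\mathbf g}-u)$ is driven by $2\vartheta P_{>N_1}B(u,h)$. Every term containing this difference thus gains a factor $N_1^{-1}$. Within the window, every term containing $\Gamma$, $u$ or the twist gains a factor $\tau^{1/3}$. The multilinear part is therefore
\[
(\vartheta\tau)^4\Big(\br{\phi,H(h_4)H(h_3)H(h_2)H(h_1)\xi_{t_1}}+O\big(N_0^C(N_1^{-1}+\tau^{1/3})\big)\Big),\qquad H(h)=2B(h,\cdot).
\]
This part is orthogonal in $L^2(\mathbf g)$ to the rest of $F_4$. By Lemma \ref{alg}, $\|F_4\|_{L^2(\mathbf g)}\ge(\vartheta\tau)^4\Theta^{-C}$.

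For Gaussian polynomials of degree four, the Carbery--Wright inequality \cite{CW} states that $\Pb(|F_4|\le t\|F_4\|_{L^2})\le Ct^{1/4}$. Take $t=\Theta^{-8}$. The Taylor remainder is much smaller than $t\|F_4\|_{L^2}$. So on $G$ we have $|F|\ge\Theta^{-C_0}$, outside $\mathbf g$-probability $C\Theta^{-2}$. This proves the lemma.
\end{proof}

\end{document}
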